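\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cI{\mathcal I}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\cR{\mathcal R}
\newcommand\bE{\mathbf E}
\newcommand\jb[1]{\langle #1\rangle}
\renewcommand\Re{\operatorname{Re}}

\title{Conditional Landau damping of Penrose-unstable equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Adapting Zumbrun's approach to unstable viscous shocks, we determine what remains of nonlinear Landau damping for the Vlasov--Poisson system on $\T^d\times\R^d$ when the Penrose condition fails. Near an equilibrium with $p$ growing modes and no neutral ones, Gevrey-$3$ perturbations are damped on a smooth center stable manifold of codimension $p$. Every other small perturbation generates a field of order one. In Gevrey classes of order less than $3$, we construct the corresponding manifold through damped solutions of any size, its codimension being the number of growing modes of the final state. We also show that the data, of any size, that scatter to an unstable state form a meager set.
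\end{abstract}

\tableofcontents

\section{Introduction}

Nonlinear Landau damping on the torus was proved by Mouhot and Villani \cite{MV}. It was extended to Gevrey classes of order less than $3$ in \cite{BMM,GNR}, and to order $3$ by Ionescu, Pausader, Wang, and Widmayer \cite{IPWW}. These theorems assume the linear stability condition of Penrose \cite{Pe}. Recent work on the whole space, such as \cite{IN}, likewise concerns equilibria without growing modes.

When growing modes are present, as in the two-stream and Jeans instabilities, only special solutions have been described. Suitably chosen perturbations are known to grow nonlinearly \cite{GS,HH,Ba,BEH}; see \cite{Cr} for formal expansions of the unstable manifold. In the other direction, damped solutions can be built backward from $t=\infty$ \cite{CM,HV}, and this has been done nonperturbatively for the HMF model in \cite{BCR}. These results leave open which Cauchy data near an unstable equilibrium are damped, and what the other data do.

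We answer this question by the strategy of Zumbrun \cite{Z1} for unstable shocks, whose neutral spectrum is also not separated by a gap from the decaying dynamics. There the finitely many growing modes are determined by integration from $t=\infty$. They are then quadratically small, so that the decay estimates of the stable case still close.

Consider the system
\begin{equation}\label{VP}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad
E=E[F]:=\sigma\nabla\Delta^{-1}(\rho-\bar\rho),
\end{equation}
on $\T^d\times\R^d$, $d\ge1$. Here $\rho=\int F\,dv$ has mean $\bar\rho$, and $\sigma=1$ for plasmas, $\sigma=-1$ for gravitation. The torus has side $2\pi$ and normalized measure. Fix $\gamma\in[\frac13,\frac12]$ and $q=d+1$, and define spaces of real functions by
\[
\|f\|_{\cG^b}^2=\sum_{|\alpha|\le q}\sum_{k}\int e^{2b\jb{k,\eta}^\gamma}|\partial_\eta^\alpha\hat f(k,\eta)|^2d\eta,
\qquad \|f\|_W^2=\sum_{|\alpha|\le q}\|v^\alpha f\|_{H^{d+3}}^2 .
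\]
The largest of the Gevrey classes, $\gamma=\frac13$, is Gevrey-$3$. Fix any $\delta>0$ and set $X=\cG^{8\delta}$. On the equilibrium $\mu=\mu(v)$ we assume:

\medbreak
(H0) $\mu\in X$.
\medbreak

\noindent Its dispersion function is
\[
D(k,\lambda)=1+\sigma\int_0^\infty e^{-\lambda t}\,t\,\hat\mu(kt)\,dt,\qquad k\in\mathbb Z^d\setminus\{0\},\quad \Re\lambda\ge0 .
\]
Our one spectral assumption excludes neutral modes:

\medbreak
(D1) $D(k,\lambda)\ne0$ whenever $\Re\lambda=0$.
\medbreak

\noindent A \emph{growing mode} is a zero $(k,\lambda)$ of $D$ with $\Re\lambda>0$. Let $\cI$ be the set of triples $(k,\lambda,m)$ in which $(k,\lambda)$ is a growing mode and $m\ge0$ is an integer less than its multiplicity. The cardinality $p$ of $\cI$ is finite, and the Penrose condition is (D1) together with $p=0$. The center stable subspace
\[
\Sigma_{cs}=\Big\{f\in X:\ \iint\frac{e^{-ik\cdot x}f(x,v)}{(\lambda+ik\cdot v)^{m+1}}\,dx\,dv=0\ \text{ for all }(k,\lambda,m)\in\cI\Big\}
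\]
has codimension $p$. Let $U$ be any complement of it in $X$.

We call $F(t,x+tv,v)$ the \emph{profile} of $F$. A global solution \emph{scatters} if its profile converges in $W$. The $x$-average of the limit, which is the weak limit of $F(t)$, is the \emph{final state}. The solution is \emph{damped} if, for some $F_\infty\in\cG^c$ and $c,C_0>0$,
\begin{equation}\label{damp}
\|E(t)\|_{L^\infty}+\|F(t,x+tv,v)-F_\infty\|_{\cG^c}\le C_0e^{-ct^\gamma},\qquad t\ge0 .
\end{equation}

\begin{theorem}\label{t:cs}
Assume (H0) and (D1). There is a $C^\infty$ map $\Phi$ from a ball about $0$ in $\Sigma_{cs}$ to $U$, with $\|\Phi(w)\|_X\le C\|w\|_X^2$, whose graph $\cM_{cs}=\{w+\Phi(w)\}$ has the following property. For $f_0\in\cM_{cs}$, the solution with data $\mu+f_0$ is global and satisfies \eqref{damp} with $C_0=C\|f_0\|_X$, where $c$ and $C$ do not depend on $f_0$.
\end{theorem}

For $p=0$ this is the damping theorem of \cite{IPWW}. Our main result is that nothing intermediate occurs off the manifold.

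\begin{theorem}\label{t:escape}
Assume (H0) and (D1). There are $\eps_0,\eps_1,\theta>0$ such that, if $\|f_0\|_X<\eps_1$ and $f_0=w+\Phi(w)+z$ with $0\ne z\in U$, then the solution with data $\mu+f_0$ exists up to a time
\[
t\le\theta^{-1}\log(1/\|z\|_X)\qquad\text{at which}\qquad\|E(t)\|_{L^2}\ge\eps_0 .
\]
Within the ball $\|f_0\|_X<\eps_1$, the manifold $\cM_{cs}$ consists exactly of the data whose field stays below $\eps_0$ in $L^2$. In particular it is independent of $U$, invariant under translation in $x$, and locally invariant under the forward flow.
\end{theorem}

The remaining two results require no smallness.

\begin{theorem}\label{t:large}
Let $\gamma>\frac13$, and let $F^*$ be a global solution whose profile is bounded in $X$. Then $F^*$ is damped. Suppose that its final state satisfies (D1) and has $p$ growing modes, counted with multiplicity. Then, for some $\beta_0>0$ and in some $X$-neighborhood of $F^*(0)$, the data whose profiles stay for all time within $W$-distance $\beta_0$ of the profile of $F^*$ form a $C^\infty$ submanifold of codimension $p$. All of these data are damped.
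\end{theorem}

Every damped solution has a profile bounded in $X$ if $\delta$ is small. Thus damping to a Penrose-stable state is stable under perturbation, however large the solution. In the opposite case (D1) is not needed.

\begin{theorem}\label{t:meager}
Let $\mathcal X$ be a Fr\'echet space continuously and densely embedded in $W$, for example $X$, the Schwartz space, or $W$. The data whose solutions scatter to a final state with a growing mode form a meager subset of $\mathcal X$. If the nonnegative elements of $\mathcal X$ span a dense subspace, the same holds within the cone of nonnegative data.
\end{theorem}

\subsection{Discussion and open problems}

For example, let $\sigma=-1$ and let $\mu$ be the Maxwellian of mass $M$ and unit temperature. Then $\operatorname{Im}D(k,i\omega)$ has the sign of $\omega$, and $D(k,0)=1-M/|k|^2$. So (D1) holds unless $M=|k|^2$ for some $k$, and $p=\#\{k:0<|k|^2<M\}$ by the argument principle. Our results therefore cover the Jeans instability at every noncritical mass. For any finite sum of Maxwellians, with either sign $\sigma$, condition (D1) fails for at most countably many values of the total mass. This covers the two-stream instability.

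We take two ideas from \cite{Z1}. The first is the quadratic slaving described above. The second is the use of a slowly growing exponential weight to recognize the solutions that do not escape. The truncation used there is unavailable here, since \eqref{VP} loses a derivative and free transport makes $\nabla_vF$ grow. We therefore reverse the order of the argument. We first construct damped solutions, and then compare every other solution with one of them. In the exponential weight this comparison needs no control of plasma echoes, which is why it can be continued until the field is of order one.

The frequency-dependent weight of Section \ref{s:cs}, and the way it controls echoes at $\gamma=\frac13$, are adapted from \cite{IPWW}. Boundedness in a high norm and contraction in a low norm were used to construct center stable manifolds in \cite{Z2}. Bootstrap arguments with exponential growth appear in \cite{GS}, and for the electric field in \cite{Li}.

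We do not describe a solution after its field has become large, and it might be damped later. We also leave open the marginal case, in which (D1) fails, and Theorem \ref{t:large} at $\gamma=\frac13$.

\medskip
{\bf Plan of the paper.}
Section \ref{s:lin} treats the linearized problem. Section \ref{s:cs} constructs the manifold, and Section \ref{s:esc} proves instability off it. Large solutions are treated in Section \ref{s:large}. Two lemmas are proved in Appendix \ref{s:app}.

\section{Linearized theory}\label{s:lin}

We use the standard Cauchy theory (see, e.g., \cite{Gl}). System \eqref{VP} is locally well posed in $W$. A classical solution with $\jb v^q(|F|+|\nabla F|)$ bounded continues as long as $\rho$ stays bounded.

\subsection{Reduced equations}

Write $F=\mu+f$ and $g(t,x,v)=f(t,x+tv,v)$. We encode a field $E$ by scalars $e(t,k)=\overline{e(t,-k)}$, $k\ne0$, through $\hat E=-i\sigma e\,k/|k|$. Thus $\|E\|_{L^2}=\|e\|_{\ell^2}$, and the self-consistent field has $e=\hat\rho/|k|$. Put
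\[
\bE(t,x,v)=E(t,x+tv),\qquad \nabla^t=\nabla_v-t\nabla_x .
\]
Transport of $F$ by a given field reads $\partial_tg+\bE\cdot\nabla^t(\mu+g)=0$. By Duhamel's formula for free transport, the given field is self-consistent if and only if
\begin{equation}\label{vol}
e+K*e=Sf(0)+B(e,g).
\end{equation}
Here $*$ is convolution in time, functions on $t\ge0$ are extended by zero, and
\begin{gather*}
K_k(t)=\sigma t\hat\mu(kt),\qquad Sh(t,k)=\hat h(k,kt)/|k|,\\
\cR(J)(t,k)=-i\int_0^t(t-s)\frac{k}{|k|}\cdot\hat J(s,k,k(t-s))\,ds,\\
B(e,g)=\cR(Ef)=-\sigma\sum_{l\ne0}\frac{k\cdot l}{|k||l|}\int_0^t(t-s)e(s,l)\hat g(s,k-l,kt-ls)\,ds .
\end{gather*}

Let $\|h\|_H=\|\jb v^{q/2}h\|_{L^2}$ and $|h|_\infty=\|\jb v^qh\|_{L^\infty}$. Since $q>d$, we have $\sum_k\sup_\eta|\hat h(k,\eta)|^2\lesssim\|h\|_H^2$, and
\begin{equation}\label{soft}
\|\cR(J)(t)\|_{\ell^2}\lesssim\int_0^t(t-s)\|J(s)\|_H\,ds,\qquad \|Eh\|_H\lesssim\|E\|_{L^2}|h|_\infty .
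\end{equation}

The difference $h=F^1-F^2$ of two solutions satisfies
\begin{equation}\label{diff}
\partial_th+v\cdot\nabla_xh+E^1\cdot\nabla_vh+E[h]\cdot\nabla_vF^2=0 .
\end{equation}
With coefficients $F^1=F^2$, this is the linearized equation, and its flow over a finite time is an isomorphism of $H$. If $\int\|E^1\|_{L^\infty}dt\lesssim1$ and $|\nabla_vF^2|_\infty\lesssim\jb t$, the weighted $L^2$ estimate for \eqref{diff} gives
\begin{equation}\label{Hest}
\|h(t)\|_H\lesssim\|h(t_0)\|_H+\jb t\int_{t_0}^t\|E[h]\|_{L^2}\,ds,\qquad 0\le t_0\le t .
\end{equation}

\subsection{Projector and Green kernel bounds}

For a source $R(t,k)$ define
\[
\Pi R=\Big(\int_0^\infty t^me^{-\lambda t}R(t,k)\,dt\Big)_{(k,\lambda,m)\in\cI},\qquad \pi=\Pi S .
\]
The entries indexed by $(k,\lambda,m)$ and $(-k,\bar\lambda,m)$ are conjugate, so we regard $\Pi R$ as an element of $\R^p$. Up to factors $m!/|k|$, the entries of $\pi$ are the functionals defining $\Sigma_{cs}$. They are bounded on $H$ and linearly independent, and $X$ is dense in $H$. Hence $\pi:U\to\R^p$ is an isomorphism.

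\begin{lemma}\label{l:green}
Assume (H0) and (D1). Then $p<\infty$. There are kernels $G_k$ on $\R$, supported in $t\ge0$ for all but finitely many $k$, with
\[
\sup_k\Big(\|G_k\|_{L^\infty}+\int e^{7\delta|kt|^\gamma}(|G_k|+|K_k|)\,dt\Big)<\infty,
\]
and linear combinations $G^u_k$ of the functions $t^me^{\lambda t}$, $(k,\lambda,m)\in\cI$, such that $G_k+G_k^u=0$ for $t<0$ and the solution of $e+K*e=R$ is
\begin{equation}\label{res}
e(t)=R(t)+\int_0^t(G+G^u)(t-s)R(s)\,ds .
\end{equation}
\end{lemma}

The proof is in Appendix \ref{s:app}. For bounded $R$, we may extend the integral in \eqref{res} to $(0,\infty)$ and split it in two. The part containing $G^u$ vanishes if $\Pi R=0$.

\section{Center stable manifold}\label{s:cs}

We work near a reference solution $F^*=\mu+f^*$ in one of two cases:

\medbreak
(a) $f^*=0$, $\mu\in X$, and $\gamma\ge\frac13$;

(b) $\gamma>\frac13$, the profile of $F^*$ is bounded in $X$, and $\mu$ is its final state.
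\medbreak

\noindent In case (b), Sobolev embedding in $\eta$ and the identity $\hat\rho(t,k)=\hat g(t,k,kt)$ show that $E^*$ decays like $e^{-ct^\gamma}$. The time derivative of the profile is therefore integrable in $W$, so the final state exists. It lies in $X$ by Fatou's lemma. In both cases, with $\xi=(k,\eta)$,
\begin{equation}\label{bg}
\begin{gathered}
|e^*(t,k)|\lesssim e^{-8\delta\jb{k,kt}^\gamma},\qquad|\hat g^*(t,\xi)|\lesssim e^{-8\delta\jb\xi^\gamma},\\
\sup_\eta e^{7\delta\jb\eta^\gamma}|\hat g^*(t,0,\eta)|\to0\quad\text{as }t\to\infty .
\end{gathered}
\end{equation}

\subsection{Preliminary estimates}

For $a\in[\delta/2,4\delta]$ and $r=\jb\xi$, set $A_a(t,\xi)=e^{\psi_a(t,r)}$, where
\[
\psi_a(t,r)=e^{-L\arctan t}\,r^\gamma\Big(a+\delta(1+t)^{-1/4}+\delta(1+tr^{-2/3})^{-1/4}\Big).
\]
The constant $L$ is fixed in Lemma \ref{l:transport}. Constants below are uniform in $a$, and we often omit this index. We have $cr^\gamma\le\psi\le6\delta r^\gamma$ and $\gamma\psi\le r\partial_r\psi\le\frac23\psi$. The last bound gives $\psi(r_1+r_2)\le\psi(r_1)+\frac23\psi(r_2)$ for $r_2\le r_1$. Hence, at each time,
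\begin{equation}\label{sub}
A(\xi_1+\xi_2)\le A(\xi_1)A(\xi_2)e^{-\psi(\varrho)/3},\qquad\varrho=\min(\jb{\xi_1},\jb{\xi_2}).
\end{equation}
For $g$ continuous in time with values in $H$, and $e$ continuous in time, define
\begin{gather*}
\|g\|_{a,t}^2=\sum_{|\alpha|\le q}\|A_a(t)\partial^\alpha_\eta\hat g\|_{\ell^2L^2}^2,\qquad\|g\|_{Y_a}=\sup_{t\ge0}\|g(t)\|_{a,t},\\
\|e\|_{Z_a}^2=\sum_{k\ne0}\sup_{t\ge0}\big|\jb t^3A_a(t,k,kt)e(t,k)\big|^2 .
\end{gather*}
Since $\nabla_\eta\psi$ is bounded, Sobolev embedding on unit balls gives
\begin{equation}\label{trace}
\sum_k\sup_\eta|A_a(t)\hat g(k,\eta)|^2\lesssim\|g\|_{a,t}^2 .
\end{equation}
The same embedding shows that $S:X\to Z_a$ is bounded. Note that $\mu,g^*\in Y_{4\delta}$ and $e^*\in Z_{4\delta}$.

\begin{lemma}\label{l:transport}
There are $L,c_0>0$ such that, if $\|e\|_{Z_a}\le c_0$, the solution of $\partial_tg+(\bE^*+\bE)\cdot\nabla^tg=\varphi$ satisfies
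\[
\|g\|_{Y_a}\lesssim\|g(0)\|_{a,0}+\int_0^\infty\|\varphi\|_{a,t}\,dt .
\]
Moreover, for all $e$, $g$ and $a<a'$,
\begin{equation}\label{prod}
\|\bE\cdot\nabla^tg\|_{a,t}\le C_{a'-a}\jb t\,\|A_a(t,l,lt)e(t,l)\|_{\ell^2}\|g\|_{a',t}.
\end{equation}
\end{lemma}

The proof is in Appendix \ref{s:app}. The next lemma controls the echoes.

\begin{lemma}\label{l:echo}
We have $\|B(e,g)\|_{Z_a}\lesssim\|e\|_{Z_a}\|g\|_{Y_a}$. The operators $B(\cdot,g^*):Z_a\to Z_a$ and $B(e^*,\cdot):Y_a\to Z_a$ are compact, and for every $\beta>0$,
\begin{equation}\label{ehr}
\begin{aligned}
\|B(e,g^*)\|_{Z_a}&\le\beta\|e\|_{Z_a}+C_\beta\|e\|_{Z_{\delta/2}},\\
\|B(e^*,g)\|_{Z_a}&\le\beta\|g\|_{Y_a}+C_\beta\|g\|_{Y_{\delta/2}} .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Write $\tau=t-s$, $j=k-l$, $r=\jb{k,kt}$ and $\chi=tr^{-2/3}$. Differentiating $\psi$ in time gives
\begin{equation}\label{Delta}
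\Delta:=\psi(s,r)-\psi(t,r)\ge c\tau\big(r^\gamma\jb t^{-5/4}+r^{\gamma-2/3}(1+\chi)^{-5/4}\big).
\end{equation}
Set $\cK=\tau\jb t^3\jb s^{-3}e^{-\Delta}$.

\emph{Kernel bounds.} If $t\ge2$ and $s\le t/2$, then $\Delta\ge cr^{1/12}$ because $t\le r$, and so $\cK\lesssim r^{-2}$. Otherwise $\jb t\approx\jb s$, and the first term of \eqref{Delta} gives $\cK\lesssim\jb s^{5/4}r^{-\gamma}$. In all cases, therefore,
\begin{equation}\label{Ka}
\cK\lesssim\jb s^2r^{-1/3}.
\end{equation}

Next consider $I=\int_0^t\cK\jb{kt-ls}^{-3}ds$. The regions $t\le2$ and $s\le t/2$ contribute $O(r^{-1/3})$. In the remaining region, $\cK\lesssim\tau e^{-\Delta}$ and $r\approx|k|t$. If $j=0$, this region contributes at most $C\int\tau\jb{k\tau}^{-3}d\tau\lesssim|k|^{-2}$.

Let $j\ne0$, and note that $kt-ls=k\tau+js$ and $|l|^{-1}\lesssim\jb j/|k|$. Where $|k|\tau\le t/4$, we have $|kt-ls|\ge t/4$, and the contribution is at most $C/(|l|t)\lesssim\jb j/r$. Elsewhere, $y:=|k|\tau/t\ge\frac14$. With $\Lambda=r^{\gamma-1/3}\ge1$, we have
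\[
\tau/|k|\approx y\chi^3,\qquad\Delta\ge c\Lambda y\chi^2(1+\chi)^{-5/4}.
\]
Using $e^{-\Delta}\le\Delta^{-1}$ for $\chi\le1$ and $e^{-\Delta}\lesssim\Delta^{-4}$ for $\chi\ge1$, we get $\tau e^{-\Delta}/|k|\lesssim\Lambda^{-1}$. Since $\int\jb{kt-ls}^{-3}ds\lesssim|l|^{-1}$, we conclude that
\begin{equation}\label{Kb}
I\lesssim\jb j\,r^{1/3-\gamma}\quad(j\ne0),\qquad I\lesssim1\quad(j=0).
\end{equation}

\emph{Boundedness.} Put
\[
\mathsf e_l=\sup_s\jb s^3A(s,l,ls)|e(s,l)|,\qquad \mathsf g_j(s)=\sup_\eta A(s,j,\eta)|\hat g(s,j,\eta)| .
\]
Apply \eqref{sub} at time $s$ to $(k,kt)=(l,ls)+(j,kt-ls)$. This bounds $\jb t^3A(t,k,kt)|B(e,g)(t,k)|$ by a constant times
\begin{equation}\label{two}
\sum_l\int_0^t\cK\,\mathsf e_l\,\mathsf g_j(s)\Big(\jb l^{-d-1}\jb s^{-4}+\jb j^{-d-2}\jb{kt-ls}^{-3}\Big)ds .
\end{equation}
By \eqref{Ka}, the first part is at most $Cr^{-1/3}\sum_l\jb l^{-d-1}\mathsf e_l\int_0^\infty\jb s^{-2}\mathsf g_{k-l}(s)\,ds$. By \eqref{Kb}, the second is at most $C\|g\|_{Y_a}\sum_j\jb j^{-d-1}\mathsf e_{k-j}$. Take the supremum in $t$ and then the $\ell^2$ norm in $k$. Young's inequality and \eqref{trace} give the first assertion.

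\emph{Compactness.} Only case (b) needs proof. If $e=e^*$, the extra decay in \eqref{bg} supplies the factor $\jb l^{-d-1}\jb s^{-4}$ at all frequencies. Only the first part of \eqref{two} is then needed, and it carries the factor $r^{-1/3}$.

If $g=g^*$, only the second part is needed, for the same reason. Its terms with $j\ne0$ carry the factor $r^{1/3-\gamma}$. The term $j=0$ carries the factor $r^{-1/3}+|k|^{-2}\omega(t)$, where $\omega$ is bounded and tends to zero by \eqref{bg}.

All of these factors tend to zero as $r\to\infty$. Hence both operators are norm limits, uniformly in $a$, of their products with continuous cutoffs to $r\le R$. The truncated operators involve finitely many $k$ and bounded $t$, and their outputs have bounded $t$-derivatives. They are compact by the Arzel\`a--Ascoli theorem. Finally, all $Z_a$ norms are equivalent on $r\le R$, which gives \eqref{ehr}.
\end{proof}

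\begin{lemma}\label{l:lin}
Under (D1), the map $e\mapsto e+K*e$ is an isomorphism of $Z_a$ onto the codimension-$p$ subspace $\ker\Pi\subset Z_a$. Its inverse is bounded uniformly in $a$.
\end{lemma}

\begin{proof}
Let $\omega_k(t)=\jb t^3A(t,k,kt)$. For $s\le t$, monotonicity of $A$ in time and \eqref{sub} give $\omega_k(t)\lesssim e^{7\delta|k(t-s)|^\gamma}\omega_k(s)$. For fixed $k$, the function $\omega_k$ is eventually increasing, because $t\partial_t\psi\ge-(\frac14+o(1))\psi$ and $\gamma>\frac14$. So $\omega_k(t)\le C_k\omega_k(s)$ for $s\ge t$. By Lemma \ref{l:green}, convolution with $K$ and with $G$ is bounded on $Z_a$.

The Laplace transform of $e+K*e$ has the factor $D$, so $\Pi(e+K*e)=0$. Conversely, if $\Pi R=0$, then \eqref{res} reduces to $e=R+G*R\in Z_a$. The map $\Pi$ is onto because $\Pi S$ is.
\end{proof}

\subsection{Fixed-point construction and smoothness}

For $y=(h,e)\in X\times Z_a$, put $\|y\|_a=\|h\|_X+\|e\|_{Z_a}$. When this is small, let $g[y]$ solve
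\[
\partial_tg+(\bE^*+\bE)\cdot\nabla^tg=-\bE\cdot\nabla^t(\mu+g^*),\qquad g(0)=h .
\]
Lemma \ref{l:transport} gives $\|g[y]\|_{Y_a}\lesssim\|y\|_a$ for $a\le3\delta$. By \eqref{vol}, $\mu+g^*+g[y]$ is the profile of a solution of \eqref{VP} with field $E^*+E$ exactly when
\[
\cF(y):=e+K*e-Sh-B(e,g^*)-B(e^*+e,g[y])=0 .
\]

Given $y_1,y_2$ with $\|y_i\|_{3\delta}\le\eps$, write $g_i=g[y_i]$. Define linear operators on $y=(h,e)$ as follows. Let $\Gamma[y_1,y_2]y$ be the solution of
\[
\partial_tg+(\bE^*+\bE_1)\cdot\nabla^tg=-\bE\cdot\nabla^t(\mu+g^*+g_2),\qquad g(0)=h,
\]
and let
\[
\cA[y_1,y_2]y=e+K*e-Sh-B(e,g^*+g_2)-B(e^*+e_1,\Gamma[y_1,y_2]y).
\]
Subtracting the equations for $g_1$ and $g_2$ gives
\begin{equation}\label{secant}
\cF(y_1)-\cF(y_2)=\cA[y_1,y_2](y_1-y_2).
\end{equation}
Write $\Gamma_0$ and $\cA_0$ for the operators at $y_1=y_2=0$. Then $\cA_0(h,e)=0$ says that $e$ is the field of the linearized solution about $F^*$ with data $h$. We isolate the linear property that is needed:

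\medbreak
(A) There is a $p$-dimensional $U\subset X$ such that $\cA_0:U\times Z_a\to Z_a$ is invertible, with inverse $\cA_0^{-1}$ bounded uniformly for $\delta\le a\le3\delta$.
\medbreak

\noindent Under (A), the $U$-component of $\cA_0^{-1}\cA_0(h,0)$ defines a bounded projection of $X$ onto $U$. Its kernel $\Sigma$ consists of the data whose linearized field lies in $Z_{3\delta}$.

\begin{proposition}\label{p:cs}
Assume (A). For small $w\in\Sigma$, the equation $\cF=0$ has a solution $y(w)=(w+\Phi(w),e)$ with $\Phi(w)\in U$ and $\|y(w)\|_{3\delta}\lesssim\|w\|_X$. The map $\Phi$ is $C^\infty$, with $\|\Phi(w)\|_X\lesssim\|w\|_X^2$. The corresponding solutions of \eqref{VP} are damped.
\end{proposition}

\begin{proof}
\emph{Step 1: approximation.} We claim that $\cA[y_1,y_2]\to\cA_0$ in norm as $\eps\to0$, as operators from $X\times Z_a$ to $Z_a$. This holds uniformly for $\delta\le a\le2\delta$, and also for $a=3\delta$ if $y_2=0$.

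In these cases $\Gamma=\Gamma[y_1,y_2]$ and $\Gamma_0$ are bounded into $Y_a$, by Lemma \ref{l:transport}. Their difference vanishes at $t=0$ and satisfies
\[
(\partial_t+\bE^*\cdot\nabla^t)(\Gamma-\Gamma_0)y=-\bE\cdot\nabla^tg_2-\bE_1\cdot\nabla^t\Gamma y .
\]
Hence $\|(\Gamma-\Gamma_0)y\|_{Y_{\delta/2}}\lesssim\eps\|y\|_a$. By \eqref{ehr}, the norm of $B(e^*,(\Gamma-\Gamma_0)y)$ is $o(1)\|y\|_a$. The remaining terms $B(e,g_2)$ and $B(e_1,\Gamma y)$ are $O(\eps)\|y\|_a$. This proves the claim.

\emph{Step 2: existence.} Consider the map
\[
(z,e)\mapsto(z,e)-\cA_0^{-1}\cF(w+z,e).
\]
By \eqref{secant} with $y_2=0$ and Step 1, it preserves a closed ball of radius $C\|w\|_X$ in $U\times Z_{3\delta}$. By the same two facts, it is a contraction of that ball in the norm of $U\times Z_{2\delta}$. The ball is complete in this norm, by Fatou's lemma. The fixed point defines $y(w)$, and \eqref{secant} gives $\|y(w_1)-y(w_2)\|_{2\delta}\lesssim\|w_1-w_2\|_X$.

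\emph{Step 3: smoothness.} Fix $w$, and let $y=y(w)$, with field $e$. Let $\tilde y$, $\tilde e$, $\tilde g$ be the increments of $y$, $e$, $g[y]$ when $w$ is replaced by $w+h$. They are $O(\|h\|_X)$ at level $a=2\delta$, and satisfy
\[
\tilde g=\Gamma[y,y]\tilde y+Q(\tilde e,\tilde g),\qquad
\cA[y,y]\tilde y=B(\tilde e,\tilde g)+B(e^*+e,Q(\tilde e,\tilde g)),
\]
where $Q$ solves $(\partial_t+(\bE^*+\bE)\cdot\nabla^t)Q=-\tilde\bE\cdot\nabla^t\tilde g$ with $Q(0)=0$.

By Step 1, $\cA[y,y]$ is uniformly invertible on $U\times Z_a$ for $\delta\le a\le2\delta$. So $(\tilde y,\tilde g)$ equals a bounded linear function of $h$ plus a quadratic function of $(\tilde y,\tilde g)$. The quadratic function is bounded from level $a'$ to level $a$ whenever $\delta\le a<a'\le2\delta$. Substitute this identity into itself $n$ times, along a decreasing list of levels. The result is a polynomial expansion of $\Phi(w+h)$ in $h$ with remainder $O(\|h\|_X^{n+1})$, uniformly in $w$.

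The coefficients are locally uniform limits of difference quotients of the Lipschitz map $\Phi$, so they are continuous in $w$. By the converse of Taylor's theorem \cite{AR}, a map with uniform expansions of order $n$ and continuous coefficients is $C^n$. Thus $\Phi$ is smooth. At $w=0$ its linear term vanishes, by the definition of $\Sigma$.

\emph{Step 4: damping.} The total field lies in $Z_{3\delta}$, so it is $O(e^{-ct^\gamma})$ in $L^\infty$. By \eqref{prod} with $a=\delta$, the time derivative of the profile is $O(\jb t^{-2}e^{-ct^\gamma})$ in $\cG^c$. This gives \eqref{damp} with $C_0\lesssim\|e^*+e\|_{Z_{3\delta}}$.
\end{proof}

\subsection{Application to homogeneous equilibria}

\begin{proof}[Proof of Theorem \ref{t:cs}]
In case (a), $\cA_0(z,e)=e+K*e-Sz$. To solve $\cA_0(z,e)=R$, we must take the unique $z\in U$ with $\pi z=-\Pi R$, and Lemma \ref{l:lin} then gives $e$. Thus (A) holds, with $\Sigma=\ker\pi=\Sigma_{cs}$. Apply Proposition \ref{p:cs}.
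\end{proof}

\section{Instability off the manifold}\label{s:esc}

We now prove Theorem \ref{t:escape}, assuming as we may that $p\ge1$. Let $F=\mu+f$ be the given solution. Let $F^c=\mu+f^c$ be the damped solution with data $\mu+w+\Phi(w)$. By construction,
\[
\|E^c(t)\|_{L^\infty}\lesssim\eps_1e^{-ct^\gamma},\qquad |f^c|_\infty\lesssim\eps_1,\qquad|\nabla_vF^c|_\infty\lesssim\jb t .
\]
Let $e$ encode the field of $h=F-F^c$. Let $3\theta$ be the smallest real part of a growing mode, and define
\[
N(t)=e^{\theta t}\Big(\|z\|_X+\sup_{s\le t}e^{-\theta s}\|e(s)\|_{\ell^2}\Big).
\]
Then $N(s)\le e^{-\theta(t-s)}N(t)$ for $s\le t$. We shall choose $\nu\in(0,1)$ small and then $\eps_1\ll\nu$. Put $\beta=\nu^{1/(d+1)}$. Implicit constants do not depend on $\nu$, $\eps_1$ or $z$.

\subsection{Nonlinear source estimate}

\begin{lemma}\label{l:source}
The solution exists up to a first time $t_*\le\theta^{-1}\log(1/\|z\|_X)$ at which $N(t_*)=\nu$. On $[0,t_*]$,
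\[
e+K*e=Sz+R,\qquad\|R(t)\|_{\ell^2}\lesssim\beta N(t).
\]
\end{lemma}

\begin{proof}
Initially $N(0)\lesssim\eps_1\ll\nu$. Suppose that $N\le\nu$ and $|f|_\infty\le1$ on $[0,t]$. The density of $h$ is then bounded, so $E[h]$ is bounded in $C^{1/2}$. Interpolation gives
\[
\|E[h](s)\|_{L^\infty}\lesssim\|e(s)\|_{\ell^2}^{1/(d+1)}\le\beta e^{-\theta(t-s)/(d+1)} .
\]
Hence $\int_0^t\|E\|_{L^\infty}\lesssim\beta$. Along characteristics, velocities change by $O(\beta)$ and $f$ changes at the rate $-E\cdot\nabla\mu$. So $|f|_\infty\lesssim\beta$, which improves the assumed bound. The solution therefore continues until $N=\nu$. This happens by the stated time, because $N\ge e^{\theta t}\|z\|_X$.

Subtracting the two equations \eqref{vol} gives $R=\cR(E[h]f+E^ch)$. By \eqref{Hest}, $\|h(s)\|_H\lesssim\jb sN(s)$, and the factor $\jb s$ is absorbed by the decay of $E^c$. Thus $\|E[h]f+E^ch\|_H\lesssim\beta N$. Now \eqref{soft} gives
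\[
\|R(t)\|_{\ell^2}\lesssim\beta N(t)\int_0^t(t-s)e^{-\theta(t-s)}ds\lesssim\beta N(t).\qedhere
\]
\end{proof}

\subsection{Proof of nonlinear instability}

\begin{proof}[Proof of Theorem \ref{t:escape}]
Define $u(t)\in\R^p$ by its entries, indexed by $\cI$:
\[
u_{k,\lambda,m}(t)=\int_0^\infty(s-t)^me^{-\lambda(s-t)}\big(Sz+\mathbf 1_{[0,t]}R\big)(s,k)\,ds .
\]
Then $u(0)=\pi z$, so $|u(0)|\approx\|z\|_X$. Also $u'=Ju+O(\|R\|_{\ell^2})$, where the eigenvalues of the constant matrix $J$ are the growing modes $\lambda$. Choose a Euclidean norm for which $(Ju,u)\ge2\theta|u|^2$.

Apply \eqref{res}, extending the integral to $(0,\infty)$ for the source $Sz$ only. The terms containing $G^u$ form a fixed linear function of $u(t)$. The terms containing $G$ are estimated by the $L^1$ bound of Lemma \ref{l:green} for $Sz$, and by the $L^\infty$ bound for $R$. We obtain
\[
\|e(t)\|_{\ell^2}\lesssim\|z\|_X+|u(t)|+\beta N(t).
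\]
Put $b(t)=e^{-\theta t}|u(t)|$. For small $\beta$ it follows that $e^{-\theta t}N(t)\lesssim\max_{[0,t]}b$, and hence
\[
b'(t)\ge\theta b(t)-C\beta\max_{[0,t]}b .
\]
Fix $\nu$ so small that $C\beta<\theta$. Then $b'(0)>0$, and $b'$ cannot vanish for a first time, since $b$ would equal its running maximum there. So $b$ is increasing, and
\begin{equation}\label{Nu}
\nu=N(t_*)\lesssim|u(t_*)| .
\end{equation}

It remains to detect $u$ in the field. Let $\tilde e=\mathbf 1_{[0,t_*]}e$. On $[0,t_*]$ we have $Sz+R=\tilde e+K*\tilde e$, and $\Pi(\tilde e+K*\tilde e)=0$. Therefore
\[
u_{k,\lambda,m}(t_*)=\int_{t_*}^\infty(s-t_*)^me^{-\lambda(s-t_*)}(Sz-K*\tilde e)(s,k)\,ds .
\]
Together with \eqref{Nu} and the bound on $E^c$, this gives
\[
\nu\lesssim\|z\|_X+\max_{[0,t_*]}\|e\|_{\ell^2}\lesssim\eps_1+\max_{[0,t_*]}\|E\|_{L^2}.
\]
Take $\eps_0$ to be a small multiple of $\nu$, and then $\eps_1\ll\eps_0$. This proves the first assertion. On $\cM_{cs}$ the field stays below $C\eps_1<\eps_0$, which proves the characterization. The invariance statements follow from it.
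\end{proof}

\section{Large solutions}\label{s:large}

\subsection{A cone estimate}

Let $F^*$ be any solution that scatters, with final state $\mu\in W$. Then $|K_k(t)|\lesssim t\jb{kt}^{-4}$. Choose $\theta>0$ such that $D$ has no zeros on $\Re\lambda=\theta$. Since $D\to1$ as $|k|+|\lambda|\to\infty$, it is bounded away from zero on that line and has finitely many zeros to its right. In this section $\Pi$ and $\pi$ are formed from those zeros.

\begin{lemma}\label{l:cone}
For every $\beta>0$ there are $t_0,\beta_0>0$ with the following property. Let $F^1,F^2$ be global solutions whose profiles stay within $W$-distance $\beta_0$ of the profile of $F^*$. Let $h\in C([0,\infty),H)$ solve \eqref{diff}, with $E[h]$ bounded in $L^2$. Then
\begin{equation}\label{cone}
|\pi h(t_0)|\le\beta\|h(t_0)\|_H .
\end{equation}
\end{lemma}

\begin{proof}
For $\beta_0\le1$, the bound in $W$ gives
\[
\|E^1\|_{L^\infty}\lesssim\jb t^{-2},\qquad|\nabla_vF^2|_\infty\lesssim\jb t,\qquad|\hat g^2(t,j,\eta)|\lesssim\jb j^{-d-1}\jb\eta^{-2}.
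\]
Start all time integrals at $t_0$. The field $e$ of $h$ satisfies
\begin{equation}\label{late}
e+K*e=(Sh(t_0))(t-t_0)+R,\qquad R=B(e,g^2)+\cR(E^1h).
\end{equation}
Let $\|e\|_\theta^2=\int_{t_0}^\infty e^{-2\theta(t-t_0)}\|e(t)\|_{\ell^2}^2dt$, which is finite. By \eqref{soft}, \eqref{Hest} and Young's inequality,
\[
\|\cR(E^1h)\|_\theta\lesssim t_0^{-1}\big(\|h(t_0)\|_H+\|e\|_\theta\big).
\]

In $B(e,g^2)$, consider each $j=k-l$ separately. The term $j=0$ has operator norm at most $C\sup_{s\ge t_0,\eta}|\hat g^2(s,0,\eta)|$. This tends to zero as $t_0\to\infty$ and $\beta_0\to0$, because $\mu$ is the final state.

For $j\ne0$, the weighted kernel is bounded by $C\jb j^{-d-1}$ times
\[
\tau e^{-\theta\tau}\jb{l\tau+jt}^{-2},\qquad\tau=t-s .
\]
The integral of this function in $t$ is bounded. Its integral in $s$ is $O(t^{-1/2})$. Indeed, if $|l|\ge\sqrt t$, it is $O(1/|l|)$. If $|l|<\sqrt t$, then either $\tau\ge\sqrt t/2$ or $|l\tau+jt|\ge t/2$. By Schur's test, the terms $j\ne0$ have total norm $O(t_0^{-1/4})$.

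Thus $\|R\|_\theta\le o(1)(\|h(t_0)\|_H+\|e\|_\theta)$. Plancherel's theorem on $\Re\lambda=\theta$, applied to \eqref{late}, gives $\|e\|_\theta\lesssim\|h(t_0)\|_H+\|R\|_\theta$. Hence $\|R\|_\theta\le o(1)\|h(t_0)\|_H$. Finally, shift time by $t_0$ and apply $\Pi$ to \eqref{late}. The left side vanishes, so $|\pi h(t_0)|\lesssim\|R\|_\theta$.
\end{proof}

We also need a finite-time observation. Let $\mathsf M:H\to H$ be the linearized flow about a solution, from time $0$ to time $t_0$. If the data of $F^1$ and $F^2$ tend in $W$ to the data of that solution, then $h=F^1-F^2$ satisfies
\begin{equation}\label{fin}
\|h(t_0)-\mathsf Mh(0)\|_H=o(\|h(0)\|_W).
\end{equation}
Indeed, the linearized solution with data $h(0)$ and its first derivatives are $O(\|h(0)\|_W)$ in $H$. It therefore solves \eqref{diff} up to an error $o(\|h(0)\|_W)$ in $H$.

\subsection{Proofs of the large-data theorems}

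\begin{proof}[Proof of Theorem \ref{t:large}]
We are in case (b), and $F^*$ is damped by Step 4 of Proposition \ref{p:cs}, which does not use (A). Take $\theta$ smaller than the real parts of all growing modes.

Since $\pi:H\to\R^p$ is onto, there are $\beta>0$ and a $p$-dimensional subspace of $H$ on which $|\pi h|\ge3\beta\|h\|_H$. Take $t_0,\beta_0$ from Lemma \ref{l:cone}, and let $\mathsf M$ be the linearized flow about $F^*$. As $\mathsf MX$ is dense in $H$, there is a $p$-dimensional $U\subset X$ with
\begin{equation}\label{U}
|\pi\mathsf Mz|\ge2\beta\|\mathsf Mz\|_H,\qquad z\in U .
\end{equation}

We verify (A). By Lemmas \ref{l:echo} and \ref{l:lin}, $\cA_0:U\times Z_a\to Z_a$ is Fredholm of index zero for $\delta/2\le a\le3\delta$. If $\cA_0(z,e)=0$, the linearized solution with data $z$ has bounded field $e$. Comparing \eqref{cone}, for $F^1=F^2=F^*$, with \eqref{U} gives $z=0$, and hence $e=0$. So $\cA_0$ is invertible at each level. For $y=(z,e)$, Lemma \ref{l:lin} and \eqref{ehr} give
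\[
\|y\|_a\lesssim\|\cA_0y\|_{Z_a}+\|y\|_{\delta/2}\lesssim\|\cA_0y\|_{Z_a},
\]
uniformly in $a$. Thus (A) holds.

Proposition \ref{p:cs} now gives a smooth codimension-$p$ manifold of damped data. Their profiles stay within $O(\|w\|_X)$ of the profile of $F^*$ in $W$.

Conversely, suppose that the solution $F^1$ with data $F^*(0)+w+\Phi(w)+z$, $z\in U$, stays within distance $\beta_0$. Let $F^2$ be the solution with $z=0$. By \eqref{cone} and \eqref{fin},
\[
|\pi\mathsf Mz|\le\beta\|\mathsf Mz\|_H+o(\|z\|_X).
\]
In a small enough neighborhood, \eqref{U} forces $z=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:meager}]
Let $F^*$ scatter to a state with a growing mode. Choose $\theta$ below the real part of that mode, so that $\pi\ne0$. Apply Lemma \ref{l:cone} with $\beta$ less than the norm of $\pi$ on $H$. Let $P$ be the set of data in $\mathcal X$ whose profiles stay within distance $\beta_0$ of the profile of $F^*$. We claim that $P$ is nowhere dense.

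Otherwise $P$ is dense in a neighborhood of some $F_0\in P$. By continuous dependence, \eqref{cone} then holds for the difference of any two solutions with data near $F_0$. Apply it to the data $F_0+\eps h_1$ and $F_0+\eps h_2$, and let $\eps\downarrow0$. With $\mathsf M$ the linearized flow along the solution from $F_0$, \eqref{fin} gives
\[
|\pi\mathsf M(h_1-h_2)|\le\beta\|\mathsf M(h_1-h_2)\|_H .
\]
The vectors $\mathsf M(h_1-h_2)$ are dense in $H$, contradicting the choice of $\beta$. In the nonnegative cone the same argument applies with $h_1,h_2\ge0$.

The profiles of scattering solutions lie in the separable space $C([0,\infty],W)$. Hence countably many of the sets $P$ cover all data that scatter to a state with a growing mode.
\end{proof}

\appendix
\section{Proofs of auxiliary lemmas}\label{s:app}

\begin{proof}[Proof of Lemma \ref{l:green}]
By (H0), $|K_k(t)|\lesssim te^{-8\delta|kt|^\gamma}$. So $K_k$ has norm $O(|k|^{-2})$ in the convolution algebra $L^1(\R,e^{7\delta|kt|^\gamma}dt)$. For large $|k|$, the function $D(k,\cdot)$ has no zeros, and a Neumann series gives $G_k$ supported in $t\ge0$. We then take $G_k^u=0$.

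Fix one of the remaining $k$. The function $D$ is analytic in $\Re\lambda>0$, continuous and nonzero on the boundary, and tends to $1$ at infinity. It therefore has finitely many zeros. We use the weighted Wiener lemma \cite{GRS}: if $\omega\ge1$ is a submultiplicative weight with $\log\omega(t)=o(|t|)$, if $K\in L^1(\omega)$, and if $1+\hat K$ has no real zero, then $(1+\hat K)^{-1}=1+\hat G$ with $G\in L^1(\omega)$. This defines $G_k$. The identity $G=-K-K*G$ gives the $L^\infty$ bound, for all $k$.

Let $P$ be the sum of the principal parts of $1/D$ at its poles in $\Re\lambda>0$. Let $G^u(t)$ be the sum of the residues of $e^{\lambda t}/D$ there. Then $P$ is the Laplace transform of $\mathbf 1_{t>0}G^u$ for large $\Re\lambda$, and of $-\mathbf 1_{t<0}G^u$ on the imaginary axis.

The function $1/D-1-P$ belongs to the Hardy space $H^2$ of the right half-plane. By the Paley--Wiener theorem, $G+G^u=0$ for $t<0$. It follows that $G+G^u$ has Laplace transform $1/D-1$ for large $\Re\lambda$, which is \eqref{res}.
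\end{proof}

\begin{proof}[Proof of Lemma \ref{l:transport}]
The Fourier transform of $\bE h$ at $\xi$ is $\sum_l\hat E(t,l)\hat h(\xi')$, where $\zeta=(l,lt)$ and $\xi'=(k',\eta')=\xi-\zeta$. The symbol of $\nabla^t$ is bounded by $\jb t\jb{\xi'}$. With $\varrho=\min(\jb\zeta,\jb{\xi'})$, we have
\begin{equation}\label{young}
\varrho\,e^{-\psi(\varrho)/3}\le C_L\big(\jb l^{-d}+\jb{k'}^{-d}\big).
\end{equation}
Together with \eqref{sub} and Young's inequality, this shows that multiplication by $\bE$ has norm at most $C_L\|A(t,l,lt)e\|_{\ell^2}$ in the $A$-weighted $L^2$ space. Since $\jb\xi A_a\le C_{a'-a}A_{a'}$, estimate \eqref{prod} follows.

For the energy estimate, put $\bE^\sharp=\bE^*+\bE$. The functions $h_\alpha=v^\alpha g$ satisfy
\[
(\partial_t+\bE^\sharp\cdot\nabla^t)h_\alpha=v^\alpha\varphi+(\bE^\sharp\cdot\nabla_vv^\alpha)\,g .
\]
The operator $\bE^\sharp\cdot\nabla^t$ is skew-adjoint on $L^2$, so only its commutator with $A$ contributes. We claim that, with an absolute constant $C$,
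\begin{equation}\label{comm}
\jb{\xi'}|A(\xi)-A(\xi')|\le C\varrho\,e^{-\psi(\varrho)/3}A(\zeta)A(\xi')\Big(1+\sqrt{\psi(\jb\xi)\psi(\jb{\xi'})}\Big).
\end{equation}
If $\jb\zeta\le\jb{\xi'}/2$, this follows from the mean value theorem, the bound $|\nabla A|\le\psi A/r$, and \eqref{sub} along the segment from $\xi'$ to $\xi$. Otherwise $\jb{\xi'}\le2\varrho$, and we bound $A(\xi)$ and $A(\xi')$ separately.

For the field $E^*$, use $\varrho\le\jb\zeta$ in \eqref{comm}. By \eqref{bg}, $\jb t\sum_l\jb\zeta A(\zeta)|e^*(t,l)|\lesssim\jb t^{-2}$, with a constant independent of $L$. For the field $E$, use \eqref{young}. The commutators and the terms $(\bE^\sharp\cdot\nabla_vv^\alpha)g$ then contribute to $\frac12\frac d{dt}\|g\|_{a,t}^2$ at most
\[
(C^*+C_L\|e\|_{Z_a})\jb t^{-2}\sum_{|\alpha|\le q}\big\|(1+\psi)^{1/2}A\hat h_\alpha\big\|_{\ell^2L^2}^2,
\]
where $C^*$ is independent of $L$. On the other hand, $-\partial_t\psi\ge L\jb t^{-2}\psi$. Taking $L=C^*+1$ and $c_0=1/C_L$, we obtain
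\[
\frac d{dt}\|g\|_{a,t}\le L\jb t^{-2}\|g\|_{a,t}+\|\varphi\|_{a,t},
\]
and Gronwall's inequality gives the result. To justify the computation, apply it to Fourier truncations of the linear system for $(h_\alpha)$ and pass to the limit, using uniqueness in $L^2$.
\end{proof}

\end{document}
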